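\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.6em}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\H{\mathfrak H}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\tW{\widetilde W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}

\title[Double affine Hecke algebras at roots of $1$]{Centers and modules of the double affine\\ Hecke algebras at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

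\begin{document}

\begin{abstract}
Let $\H(q,t)$ be a double affine Hecke algebra of any type and of rank $n$. Let $q$ be a root of unity whose order $\ell$ is prime to an integer determined by the lattices. For all parameters $t$ we identify the center of $\H(q,t)$ with that of $\H(1,t^\ell)$, and we compare the modules of the two algebras. For nonresonant $t$ their categories of finite-dimensional modules are equivalent, with dimensions in the ratio $\ell^n$. Whenever both algebras are regular, they have equally many irreducible modules at each central character. For $t=q^k$ this yields a count of the irreducible modules by stabilizers in the Weyl group, and a translation principle in the variable $k/\ell$.
\end{abstract}

\maketitle

{\footnotesize {\bf 2020 MSC Primary:} 20C08; {\bf Secondary:} 16G30, 17B37, 33D80.}

\section{Introduction}\label{s:intro}

All algebras below are unital associative algebras over $\C$, and $Z(\mathcal A)$ stands for the center of $\mathcal A$.

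The double affine Hecke algebra (DAHA) was attached to the reduced affine root systems by Cherednik \cite{Ch} and to type $(C_n^\vee,C_n)$ by Sahi \cite{Sa}. It is built from a Weyl group $W$ and two lattices $X$, $Y$ of rank $n$, and it depends on a scalar $q$ and on a few parameters $p=(p_i)$. We denote it by $\H(q,p)$. In the reduced types the $p_i$ are the Hecke parameters $t_\alpha$.

When $q$ is a root of unity the DAHA is finite over its center. One then wants to know the center, and the irreducible modules lying over each of its points. In type $(C_1^\vee,C_1)$ at $q=1$, Oblomkov \cite{Ob1} found that the center is the coordinate ring of a cubic surface. Huang \cite{Hu} gave a presentation for the center of the universal Askey--Wilson algebra at roots of unity, as a step towards its irreducible modules. Sharpening \cite[Theorem~6.12]{EOR}, he deduced that the center of the DAHA of type $(C_1^\vee,C_1)$ at any root of unity is again given by Oblomkov's cubic. Up to signs, the parameters are simply raised to a power. The Azumaya loci of the related skein algebras were determined by Yu \cite{Yu}.

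In higher rank the center at $q=1$ and generic parameters has been identified with a character variety for $GL_n$ \cite{Ob2} and for type $(C_n^\vee,C_n)$ \cite{CR}. Varagnolo and Vasserot \cite{VV} studied the DAHA of $GL_n$ at roots of unity by means of deformed Hilbert schemes, in the spirit of the localization theorems in positive characteristic \cite{BFG,BMR}. That approach rests on a symplectic resolution. For the Weyl groups of types $D_n$ $(n\geq4)$, $E$, $F$, $G$ no such resolution exists \cite{GK,Go}.

This paper treats all types at once. Let $q$ have order $\ell$. We assume that $\ell$ is prime to an integer $m$ which measures how far $X$ and $Y$ are from being dual lattices. We have $m=1$, and hence no restriction, for the untwisted DAHA with $Y=X^*$ and for type $(C_n^\vee,C_n)$. Put
\begin{gather*}
\H=\H(q,p),\qquad\quad \H'=\H(1,p^\ell).
\end{gather*}
For all values of the parameters there is an explicit isomorphism
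\begin{gather*}
\Fr: Z(\H')\;\longrightarrow\; Z(\H)
\end{gather*}
(Theorem~\ref{thm:center}). Our main results say that the modules follow the center.

First suppose that the parameters are {\it nonresonant}. In the reduced types this means that the group generated by the $t_\alpha$ contains no $\ell$th root of unity other than $1$. Then there is an equivalence
\begin{gather*}
\{\hbox{finite-dimensional $\H'$-modules}\}\;\simeq\;\{\hbox{finite-dimensional $\H$-modules}\}
\end{gather*}
which is compatible with $\Fr$ and multiplies every dimension by $\ell^n$ (Theorem~\ref{thm:equiv}).

Next drop this condition. Call a DAHA {\it regular} if its global dimension is at most $2n$. For equal parameters $t_\alpha=t$ this holds unless $t$ is a zero of the Poincar\'e polynomial $P_W$ of $W$. If $\H$ and $\H'$ are regular, then they have the same number of irreducible modules at every central character (Theorem~\ref{thm:count}).

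The most important resonant case is $t=q^k$ with $k\in\Z$, where Cherednik's generalized Verlinde algebras occur \cite{Ch}. Take the untwisted DAHA with $Y=X^*$, and let $T$, $T^\vee$ be the tori with character lattices $X$, $Y$. Then $Z(\H)\cong\C[T\times T^\vee]^W$. If $P_W(t)\neq0$, then
\begin{gather*}
\#\{\hbox{irreducible $\H$-modules over $(b,b^\vee)$}\}
=\#\{\hbox{conjugacy classes of $W_{b,b^\vee}$}\},
\end{gather*}
where $W_{b,b^\vee}$ is the stabilizer of $(b,b^\vee)\in T\times T^\vee$. For the remaining $k$ the right-hand side is an upper bound. Moreover the category of finite-dimensional $\H$-modules depends only on the component of
\begin{gather*}
\{\lambda\in\R \mid P_W(\exp(2\pi\sqrt{-1}\,\lambda))\neq0\}
\end{gather*}
that contains $k/\ell$. For $|k|<\ell/h$, where $h$ is the Coxeter number, it is equivalent to the category of $W$-equivariant sheaves of finite length on $T\times T^\vee$ (Theorem~\ref{thm:integral}).

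The proofs describe each completion of $\H$ by the chambers of a periodic hyperplane arrangement. Shrinking the arrangement by the factor $\ell$ produces the arrangement of $\H'$, except that each family of hyperplanes is displaced. For nonresonant parameters there is no displacement. In general we deform the parameters over $\C[[\tau]]$. Once $\tau$ is inverted the displacement has no effect on the Morita class, while the Grothendieck group still records the number of irreducible modules at $\tau=0$. This argument takes the place of a symplectic resolution.

Several ingredients come from earlier work. Lemma~\ref{lem:residue} is a form of the residue construction of Ginzburg, Kapranov and Vasserot \cite{GKV}, and the passage to completions follows Lusztig \cite{Lu}. Categories of chambers were used by Liu \cite{Li} for the trigonometric DAHA. They were also used by Webster \cite{We} for Coulomb branches in positive characteristic, where the arrangement is rescaled by the characteristic. The map $\Fr$ has counterparts for Coulomb branches, due to Lonergan \cite{Lo}, and for the elliptic DAHA, due to Rains \cite{Ra}. Lemma~\ref{lem:maximal} adapts a standard argument on noncommutative crepant resolutions \cite{IW}. To our knowledge the theorems of \S\ref{s:modules} are new for general root systems. We do not prove a derived equivalence at resonant parameters, and we do not find the exact number of irreducible modules when $t=q^k$ is a zero of $P_W$.

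\section{Preliminaries}\label{s:pre}

In \S\ref{s:daha} we define the DAHA in a notation common to the reduced and nonreduced types. In \S\ref{s:finite} we collect the consequences of Cherednik's duality that will be needed. A criterion for regularity is given in \S\ref{s:gldim}.

\subsection{The double affine Hecke algebra $\H$}\label{s:daha}

Fix a root datum consisting of a lattice $X$ of rank $n$ and a reduced irreducible root system $R\subset X$, with coroots $\alpha^\vee\in X^*=\Hom(X,\Z)$ and Weyl group $W$. The roots need not span $X\otimes\Q$, so $GL_n$ is allowed. Set
\begin{gather*}
T=\Hom(X,\C^\times),\qquad\quad E=\Hom(X,\R).
\end{gather*}
In the {\it untwisted} case put $d_\alpha=1$ for all $\alpha\in R$. In the {\it twisted} case let $d_\alpha$ be the squared length of $\alpha$ divided by that of a short root. The {\it affine roots} are the functions $a=\alpha+j$ on $E$ with $j\in d_\alpha\Z$, and $s_a$ is the reflection in $a=0$. Fix a lattice $Y\subset E$ and an integer $m\geq1$ such that
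\begin{gather*}
d_\alpha\alpha^\vee\in Y,\qquad \alpha(Y)\subseteq d_\alpha\Z,\qquad d_\alpha\mid m,\qquad mX^*\subseteq Y,\qquad mY\subseteq X^*.
\end{gather*}
The group $\tW=Y\rtimes W$ acts on $E$, and it acts on affine functions by $(w\xi)(u)=\xi(w^{-1}u)$. The translation by $y\in Y$ is written $[y]$. Fix an alcove $\mathfrak a$ whose closure contains $0$. It determines the simple affine roots and the Bruhat order. Let $\Omega$ be its stabilizer in $\tW$.

From now on $q$ is a root of unity of order $\ell\geq1$ with $\gcd(\ell,m)=1$. Then $q^j$ is a well-defined $\ell$th root of unity for $j\in\Z[1/m]$. For $\xi=x+j$ with $x\in X$ and $j\in\Z[1/m]$ put $e^\xi=q^je^x\in\C[X]$. The rule $w(e^\xi)=e^{w\xi}$ defines an action of $\tW$ on $\C[X]$, and hence on $T$. Since $Y/\ell Y\cong X^*/\ell X^*$, the kernel of this action is $\ell Y$, and the $Y$-orbits in $T$ are the fibers of $b\mapsto b^\ell$.

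Each parameter $p_i\in\C^\times$ comes with a $W$-orbit $X_i\subset X$, a step $d_i$ and an offset $\kappa_i$. In the reduced types the $X_i$ are the orbits of roots, and
\begin{gather*}
p_i=t_\alpha,\qquad d_i=d_\alpha,\qquad \kappa_i=0\qquad\quad\hbox{for $\alpha\in X_i$}.
\end{gather*}
In type $(C_n^\vee,C_n)$ take $R=C_n$ untwisted, $X=Y=\Z^n$ and $m=1$. The short roots are treated as above. The parameter of the long roots is replaced by the Askey--Wilson parameters $p_1,\dots,p_4$. For these, $X_i$ consists of the halves of the long roots, $d_i=1$, and
\begin{gather*}
\kappa_1=\kappa_2=0,\qquad\quad\kappa_3=\kappa_4=\tfrac12.
\end{gather*}

We work over $\K=\C$ or $\K=\C[[\tau]]$. Fix complex numbers $\sigma_i$ which are linearly independent over $\Q$, and set
\begin{gather*}
p_i(\tau)=p_i\exp(\sigma_i\tau/\ell),
\end{gather*}
where $\tau=0$ if $\K=\C$. Let $\cO=\K[X]$. A {\it wall} is a pair $\mu=(i,\xi)$ with $\xi\in X_i+d_i\Z$. Its {\it equation} is the affine function $\xi+\kappa_i$, which is a positive multiple of an affine root. The walls form a $\tW$-set $\cM$. For a wall $\mu=(i,\xi)$ and a finite set $I$ of walls put
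\begin{gather*}
f_\mu=1-p_i(\tau)e^\xi,\qquad\quad F_I=\prod_{\mu\in I}f_\mu.
\end{gather*}
For an affine root $a$, let $F_a$ be the product of the $f_\mu$ over the walls whose equation is a positive multiple of $a$. Let $I_0$ be the set of walls whose equation is positive on $\mathfrak a$.

Consider the algebra
\begin{gather*}
\cD=\cO[\delta^{-1}]\rtimes\tW,\qquad\quad\hbox{where }\;\delta=\prod_{\alpha\in R}(1-e^{\ell\alpha}),
\end{gather*}
and its elements $\partial_a=(1-e^a)^{-1}(1-s_a)$. Let $\cN$ be the subalgebra generated by $\cO$, $\Omega$ and the $\partial_a$ with $a$ simple. It contains $\tW$, and therefore all $\partial_a$. The DAHA is the subalgebra of $\cN$ generated by $\cO$, $\Omega$ and the Demazure--Lusztig elements
\begin{gather*}
T_a=t_a-F_a\partial_a\qquad\quad\hbox{for all simple affine roots $a$}.
\end{gather*}
Here the constant $t_a$ is $t_\alpha$, $-p_1p_2$ or $-p_3p_4/q$ according to the parameters occurring in $F_a$, with $p_i(\tau)$ in place of $p_i$. It satisfies $(T_a-t_a)(T_a+1)=0$. We write $\H=\H(q,p)$ for the DAHA over $\C$, and $\H_\tau$ for the DAHA over $\C[[\tau]]$. Either of them is denoted by $\H_\K$.

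Products along reduced expressions define $T_w$ and $\partial_w$ for $w\in\tW$. Let $D_w$ be the product of $1-e^a$ over the affine roots $a$ which are positive on $\mathfrak a$ and negative on $w\mathfrak a$. The following facts are standard \cite{Ch,Ma,Sa}; see \cite{Ha} for arbitrary lattices.

\begin{enumerate}
\item[(H1)] The $T_w$ form a basis of $\H_\K$ as a left or right $\cO$-module, and the $\partial_w$ form such a basis of $\cN$. Both $T_w$ and $\partial_w$ are supported on $\{v\in\tW\mid v\leq w\}$. The coefficients of $w$ in them are $F_{I_0\setminus wI_0}/D_w$ and $\pm1/D_w$ respectively.

\item[(H2)] The $\K$-span $\H^Y$ of the $T_w$ is an affine Hecke algebra. It is the tensor product of the finite Hecke algebra $\H^W$ and a commutative subalgebra $\K[Y]$. Thus multiplication gives $\H_\K=\K[X]\otimes\H^W\otimes\K[Y]$.

\item[(H3)] There is an anti-isomorphism of $\H_\K$ onto a DAHA with the same $q$ and $m$, in which the roles of $X$ and $Y$ are exchanged. It reverses the three factors in (H2).
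\end{enumerate}

\noindent By (H1) we have $\H_\tau/\tau\H_\tau=\H$.

\subsection{Two central subalgebras of $\H$}\label{s:finite}

The subalgebra $A=\K[\ell X]^W$ is central in $\cD$. By (H3) the subalgebra $B=\K[\ell Y]^W$ of $\H^Y$ is central in $\H_\K$ as well. By (H2), the $A\otimes B$-module $\H_\K$ is a direct sum of copies of $\K[X]\otimes\K[Y]$. Hence $Z(\H_\K)$ is finite over $A\otimes B$, and $\H$ is a maximal Cohen--Macaulay module over the $2n$-dimensional ring $Z(\H)$.

\begin{lem}\label{lem:finite}
\begin{enumerate}
\item $\H$ is prime. It is an Azumaya algebra of degree $|W|\ell^n$ outside a subset of $\Spec Z(\H)$ of codimension at least $2$.
\item $Z(\H_\K)=\H_\K\cap Z(\cD)$.
\item $Z(\H)=Z(\H_\tau)/\tau Z(\H_\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
There are only finitely many distinct $f_\mu$. Choose $\delta_X\in A$, nonzero at $\tau=0$, which is divisible by $\delta$ and all $f_\mu$, and such that $\tW/\ell Y$ acts freely where $\delta_X\neq0$. Then
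\begin{gather*}
\H_\K[\delta_X^{-1}]=\cO[\delta_X^{-1}]\rtimes\tW.
\end{gather*}
This gives (ii). The right-hand side is a crossed product for the free action of $\tW/\ell Y$ on the commutative domain $\cO[\delta_X^{-1}]\rtimes\ell Y$. So it is a prime Azumaya algebra of degree $|W|\ell^n$. By (H3) there is an element $\delta_Y\in B$ with the same property. The locus $\delta_X=\delta_Y=0$ has codimension at least $2$, and (i) follows.

By (H2) the sequence $\delta_X,\delta_Y$ is regular on $\H_\tau$. Thus $\H_\tau=\H_\tau[\delta_X^{-1}]\cap\H_\tau[\delta_Y^{-1}]$. The reduced trace maps each of these two Azumaya algebras to its center, so it maps $\H_\tau$ to $Z(\H_\tau)$. Given $z\in Z(\H)$, take the reduced trace of any lift of $z$ to $\H_\tau$. It is congruent to $|W|\ell^nz$ modulo $\tau$, as one checks after inverting $\delta_X$. Hence $Z(\H_\tau)\to Z(\H)$ is onto. Its kernel is $\tau Z(\H_\tau)$ because $\H_\tau$ has no $\tau$-torsion.
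\end{proof}

\subsection{The global dimension of $\H$}\label{s:gldim}

For a proper subset $J$ of the simple affine roots, let $\H_J\subset\H$ be generated by $\C[X]$ and the $T_a$ with $a\in J$. Translate $T$ by a point at which $e^a=1$ for all $a\in J$. Then $\H_J$ becomes an affine Hecke algebra in Bernstein's presentation. It also has an Iwahori--Matsumoto presentation \cite{Lu}, and the finite parabolic subalgebras for that presentation are called {\it parahoric}.

\begin{lem}\label{lem:regular}
If the parahoric subalgebras of all $\H_J$ are semisimple, then $\H$ is regular. In particular $\H$ is regular if it is of reduced type, all $t_\alpha$ equal $t$, and $P_W(t)\neq0$.
\end{lem}
\begin{proof}
Let $\mathsf H$ be the Hecke algebra of an irreducible affine Coxeter group with $r+1$ generators. Every $\mathsf H$-module $M$ has the Coxeter resolution (compare \cite{OS})
\begin{gather}\label{e:coxeter}
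0\to\mathsf H\otimes M\to\bigoplus_{|J|=1}\mathsf H\otimes_{\mathsf H_J}M\to\cdots\to\bigoplus_{|J|=r}\mathsf H\otimes_{\mathsf H_J}M\to M\to0.
\end{gather}
It is exact for all parameters. Indeed, filter it by length. The graded piece belonging to $w$ is $M$ tensored with the complex of all subsets of $\{s\mid ws>w\}$, and this set is nonempty.

A crossed product with a finitely generated abelian group raises the global dimension of a $\C$-algebra by at most the rank of the group. Applying (\ref{e:coxeter}) to each irreducible factor, we find that $\H_J$ has global dimension at most $n$.

Now let $\mathsf H$ be generated by all the $T_a$, so that $r$ is the rank of $R$. Let $\H^\circ$ be generated by $\mathsf H$ and $\C[X]$. By (H1), $\H^\circ$ is free over $\H_J$ and $\H^\circ\otimes_{\H_J}M=\mathsf H\otimes_{\mathsf H_J}M$. So (\ref{e:coxeter}) bounds the global dimension of $\H^\circ$ by $r+n$. Finally $\H=\H^\circ\rtimes\Omega$, and $\Omega$ has rank $n-r$.

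In the special case, the parahoric subalgebras are the Hecke algebras with parameter $t$ of certain reflection subgroups $W_1\subseteq W$. These are semisimple when $P_{W_1}(t)\neq0$ \cite{GU}. The polynomial $P_{W_1}$ divides $P_W$, since the invariants of $W_1$ form a free graded module over those of $W$.
\end{proof}

\section{A local model for $\H$ at roots of unity}\label{s:local}

Throughout this section $\K=\C[[\tau]]$.

\subsection{The category of cuts}\label{s:cuts}

We begin by locating $\H_\tau$ inside $\cN$.

\begin{lem}\label{lem:residue}
$\H_\tau=\cN\cap\cL$, where $\cL=\bigoplus_{w\in\tW}F_{I_0\setminus wI_0}\,\cO[\delta^{-1}]\,w$.
\end{lem}
\begin{proof}
Since $I_0\setminus wvI_0\subseteq(I_0\setminus wI_0)\cup w(I_0\setminus vI_0)$, the space $\cL$ is an algebra. It contains the generators of $\H_\tau$.

Conversely, let $\sum g_w\partial_w\in\cN\cap\cL$ with $g_w\in\cO$, and let $w$ be maximal with $g_w\neq0$. By (H1), $g_w$ is divisible by $F_{I_0\setminus wI_0}$ in $\cO[\delta^{-1}]$. No $p_i(\tau)$ is constant, so each $f_\mu$ is prime to $\delta$ in the factorial ring $\cO$. Thus $g_w$ is divisible by $F_{I_0\setminus wI_0}$ in $\cO$. Subtract the corresponding multiple of $T_w$ and use induction on the Bruhat order.
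\end{proof}

Fix $b\in T$. Let $\Gamma$ be its stabilizer in $\tW$, and let $S$ be the completion of $\cO$ at the point $(b,\tau=0)$. Let $\cN_b$ be the subalgebra of $S[\delta^{-1}]\rtimes\Gamma$ generated by $S$, $\Gamma$ and the $\partial_a$ with $e^a(b)=1$. Let
\begin{gather*}
\cM_b=\{(i,\xi)\in\cM\mid p_ie^\xi(b)=1\}.
\end{gather*}
For the other walls $f_\mu$ is a unit of $S$.

Let $\lambda=(\lambda_i)$ be a real vector. The hyperplanes $\xi+\lambda_i=0$ with $(i,\xi)\in\cM_b$ form a locally finite $\Gamma$-stable arrangement in $E$. Each point $u$ outside these hyperplanes defines a {\it cut}
\begin{gather*}
I(\lambda,u)=\{(i,\xi)\in\cM_b\mid\xi(u)+\lambda_i>0\}.
\end{gather*}
Let $\cP(\lambda)$ be the set of cuts obtained by varying $u$. We have $\gamma I(\lambda,u)=I(\lambda,\gamma u)$ for $\gamma\in\Gamma$. Any two cuts differ by a finite set, even if they come from different $\lambda$.

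Let $\cC_b$ be the additive category whose objects are the finite formal sums of cuts, for all $\lambda$, and in which
\begin{gather}\label{e:hom}
\Hom(J,I)=\cN_b\cap\bigoplus_{\gamma\in\Gamma}F_{I\setminus\gamma J}\,S[\delta^{-1}]\,\gamma.
\end{gather}
Composition is multiplication. Note that $\gamma$ is an isomorphism from $I$ to $\gamma I$.

Let $\widehat A$ be the completion of $A=\cO^{\tW}$ at the image of $(b,0)$. Let $w_1,\dots,w_N$ represent the cosets $\Gamma\backslash\tW$. Put
\begin{gather*}
I_\nu=w_\nu I_0\cap\cM_b\quad(1\leq\nu\leq N),\qquad\quad P=I_1\oplus\cdots\oplus I_N.
\end{gather*}

\begin{prop}\label{prop:local}
\begin{enumerate}
\item There is an isomorphism $\cD\otimes_A\widehat A\cong\Mat_N(S[\delta^{-1}]\rtimes\Gamma)$ which restricts to
\begin{gather*}
\cN\otimes_A\widehat A\cong\Mat_N(\cN_b),\qquad\quad\H_\tau\otimes_A\widehat A\cong\End(P).
\end{gather*}
\item The set $\cP(\kappa)$ is the union of the $\Gamma$-orbits of $I_1,\dots,I_N$.
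\item For a $\Gamma$-invariant function $g$ on $\cP(\kappa)$, the sum $\sum_\nu g(I_\nu)$ is $\ell^n\,|Wb^\ell|$ times the mean value of the periodic function $u\mapsto g(I(\kappa,u))$.
\end{enumerate}
\end{prop}
\begin{proof}
(i): The ring $\widehat\cO=\cO\otimes_A\widehat A$ is the product of the completions of $\cO$ at the points $b_\nu=w_\nu^{-1}b$. Let $1_\nu$ be the corresponding idempotents. The isomorphism sends $z$ to the matrix with $(\nu,\nu')$-entry $w_\nu1_\nu\,z\,1_{\nu'}w_{\nu'}^{-1}$. It carries $\widehat\cO\rtimes\tW$ onto $\Mat_N(S\rtimes\Gamma)$.

The algebra $\cN\otimes_A\widehat A$ is generated by $\widehat\cO\rtimes\tW$ and the elements $1_\nu\partial_a$. If $e^a(b_\nu)\neq1$, then $1_\nu\partial_a\in\widehat\cO\rtimes\tW$. Otherwise $s_a$ fixes $b_\nu$, and the matrix of $1_\nu\partial_a$ has the single nonzero entry $\partial_{w_\nu a}$, where $e^{w_\nu a}(b)=1$. This proves the assertion on $\cN$.

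For $\gamma=w_\nu ww_{\nu'}^{-1}$ we have $w_\nu(I_0\setminus wI_0)=w_\nu I_0\setminus\gamma w_{\nu'}I_0$. So $\cL\otimes_A\widehat A$ consists of the matrices whose $(\nu,\nu')$-entry lies in $\bigoplus_\gamma F_{I_\nu\setminus\gamma I_{\nu'}}S[\delta^{-1}]\gamma$. Since $\widehat A$ is flat over $A$, the assertion on $\H_\tau$ follows from Lemma~\ref{lem:residue}.

(ii): For $\lambda=\kappa$ all the hyperplanes are affine root hyperplanes. Hence each cut in $\cP(\kappa)$ is the cut of an alcove, and $\tW$ is transitive on the alcoves.

(iii): Choose a fundamental domain $\mathfrak d\subseteq\mathfrak a$ for $\tW$. The sets $w_\nu\mathfrak d$ have equal volumes and together form a fundamental domain for $\Gamma$. The function takes the value $g(I_\nu)$ on $w_\nu\mathfrak d$, and $N=|\tW b|=\ell^n|Wb^\ell|$.
\end{proof}

\subsection{A comparison with $q=1$}\label{s:dilation}

Let $\H'=\H(1,p^\ell)$ be formed from the same root system and lattices. A prime marks the objects attached to it. Note that $p_i'(\tau)=p_i(\tau)^\ell$. Embed $\cO'$ in $\cO$ by $e^x\mapsto e^{\ell x}$, so that $A'=A$ and $\delta'=\delta$.

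Put $c=b^\ell$ and form $S'$, $\Gamma'=Y\rtimes W_c$, $\cN'_c$, $\cM'_c$ and $\cC'_c$ at this point. The $\ell$th power map of $T$ is \'etale, so $S'=S$.

The group
\begin{gather*}
\Pi=\Z[1/\ell]/\Z=\Z[1/\ell m]/\Z[1/m]
\end{gather*}
is divisible, and $m$ acts invertibly on it. Choose a homomorphism $\theta:\C^\times\to\Pi$ with $\theta(q)=1/\ell$. Choose representatives $\theta_i\in d_i\Z[1/\ell]$ of the classes $\theta(p_i)$. We call the vector $\lambda$ with entries
\begin{gather}\label{e:position}
\lambda_i=\kappa_i/\ell-\theta_i
\end{gather}
a {\it position} of $\H$.

\begin{prop}\label{prop:dilation}
There is an isomorphism
\begin{gather*}
S[\delta^{-1}]\rtimes\Gamma\;\longrightarrow\;S[\delta^{-1}]\rtimes\Gamma'
\end{gather*}
which fixes $S$, sends $[\ell y]$ to $[y]$, and carries $\cN_b$ onto $\cN'_c$. It induces an isomorphism of categories $\cC_b\to\cC'_c$ under which $I(\kappa,o+\ell u)$ corresponds to $I'(\lambda,u)$, for a suitable point $o\in E$.
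\end{prop}
\begin{proof}
We have $\theta\circ b\in\Hom(X,\Pi)=Y\otimes\Pi=Y[1/\ell]/Y$. Hence there is a point $o\in Y[1/\ell]$, unique modulo $\ell Y$, such that
\begin{gather}\label{e:origin}
\theta(e^\xi(b))\equiv\xi(o)/\ell\pmod{\Z[1/m]}\qquad\quad\hbox{for all $\xi\in X+\Z[1/m]$}.
\end{gather}
Define $\varphi:E\to E$ by $\varphi(u)=o+\ell u$. We use $\varphi$ to match the groups, the roots and the walls in turn.

By the uniqueness of $o$, each $\gamma\in\Gamma$ satisfies $\gamma o\in o+\ell Y$. Its linear part fixes $c$. Thus $\gamma'=\varphi^{-1}\gamma\varphi$ lies in $\Gamma'$. The map $\gamma\mapsto\gamma'$ sends $[\ell y]$ to $[y]$. Every element of $W_c$ is the linear part of an element of $\Gamma$, because the fiber over $c$ is the $Y$-orbit of $b$. So $\gamma\mapsto\gamma'$ is an isomorphism $\Gamma\to\Gamma'$. Both $\gamma$ and $\gamma'$ act on $\cO'$ through their common linear part, so they act alike on $S$. This defines the isomorphism of algebras.

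Let $a=\alpha+j$ be an affine root with $e^a(b)=1$. By (\ref{e:origin}),
\begin{gather*}
a(o)/\ell\in d_\alpha\Z[1/\ell]\cap\Z[1/m]=d_\alpha\Z.
\end{gather*}
Hence $a'=\ell^{-1}a\circ\varphi=\alpha+a(o)/\ell$ is an affine root. For a given $\alpha$, such $j$ exist if and only if $c(\alpha)=1$, and then they form a coset of $\ell d_\alpha\Z$. So $a\mapsto a'$ is a bijection between the affine roots used to define $\cN_b$ and $\cN'_c$. We have $(s_a)'=s_{a'}$. The denominator of $\partial'_{a'}$ is $1-(e^a)^\ell$, which is $1-e^a$ times a unit of $S$. Therefore $\cN_b$ is carried onto $\cN'_c$.

Let $\mu=(i,\xi)\in\cM_b$. In the same way, (\ref{e:origin}) gives $\xi(o)/\ell+\theta_i\in d_i\Z$, and
\begin{gather*}
\mu\;\mapsto\;\mu'=(i,\xi'),\qquad\quad\xi'=\ell^{-1}\xi\circ\varphi+\theta_i
\end{gather*}
is an equivariant bijection $\cM_b\to\cM'_c$. The element $f'_{\mu'}=1-(p_i(\tau)e^\xi)^\ell$ is $f_\mu$ times a unit of $S$. For any real number $\rho$ we have
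\begin{gather*}
\xi(\varphi(u))+\rho=\ell\,\big(\xi'(u)+\rho/\ell-\theta_i\big).
\end{gather*}
So cuts correspond to cuts, and the spaces (\ref{e:hom}) correspond as well. Taking $\rho=\kappa_i$ gives the last assertion.
\end{proof}

\section{The center of $\H$ at roots of unity}\label{s:center}

\subsection{The Frobenius isomorphism}

The center of $\cD$ consists of the $W$-invariant sums $\sum_{y\in Y}g_y\,[\ell y]$ with $g_y\in\K[\ell X][\delta^{-1}]$. Hence the embedding $\cO'\subseteq\cO$ and the rule $[y]\mapsto[\ell y]$ define an isomorphism
\begin{gather*}
\Fr:Z(\cD')\;\longrightarrow\;Z(\cD).
\end{gather*}

\begin{thm}\label{thm:center}
For all parameters, $\Fr$ restricts to isomorphisms $Z(\H'_\tau)\to Z(\H_\tau)$ and $Z(\H')\to Z(\H)$. The latter carries $A'$ onto $A$ and $B'$ onto $B$.
\end{thm}
\begin{proof}
Let $\K=\C[[\tau]]$ and $z\in Z(\cD')$. By Lemmas~\ref{lem:finite}(ii) and \ref{lem:residue}, the first isomorphism follows from the two equivalences
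\begin{gather*}
z\in\cN'\iff\Fr(z)\in\cN,\qquad\quad z\in\cL'\iff\Fr(z)\in\cL.
\end{gather*}

The pair $\cN\subseteq\cD$ comes from a pair over $\C$ by extension of scalars. So membership in $\cN$ can be tested in the completions of Proposition~\ref{prop:local}, as $b$ runs over $T$. The same holds for $\cN'$. In these completions $\Fr(z)$ and $z$ are scalar matrices, and their entries correspond under Proposition~\ref{prop:dilation}. This proves the first equivalence.

Fix $y\in Y$ and $x\in X_i$, and put $r=\max(0,-x(y))/d_i$. The walls $(i,x+j)$ in $I_0\setminus[\ell y]I_0$ are given by $\ell r$ consecutive elements $j$ of $d_i\Z$. Since $q^{d_i}$ has order $\ell$, the product of their $f_\mu$ is
\begin{gather}\label{e:norm}
\big(1-p_i(\tau)^\ell e^{\ell x}\big)^r.
\end{gather}
This is also the product of the $f'_\mu$ over the $r$ walls $(i,x+j)$ in $I_0\setminus[y]I_0$. Hence $F_{I_0\setminus[\ell y]I_0}=F'_{I_0\setminus[y]I_0}$, which proves the second equivalence. The isomorphism over $\C$ now follows from Lemma~\ref{lem:finite}(iii).

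Let $\K=\C$. Clearly $\Fr(A')=A$. Each $v\in X^*$ on which no root vanishes defines a monomial valuation of $\C(T)$. Call an element of $\cD$ {\it bounded} if all these valuations are nonnegative on all its coefficients. The bounded elements form an algebra. The functions $F_a/(1-e^a)$ have valuation $0$, so this algebra contains $\H^Y$. A bounded Laurent polynomial is constant. By (H1) and induction on the Bruhat order, $\H^Y$ is therefore the set of all bounded elements of $\H$.

The central elements of $\H$ which lie in $\C[X]\otimes\H^W$ form $A$. So (H3) gives $Z(\H)\cap\H^Y=B$. Thus $B$ and $B'$ are the sets of bounded elements of the two centers, and these correspond under $\Fr$.
\end{proof}

In type $(C_1^\vee,C_1)$, Theorem~\ref{thm:center} and \cite{Ob1} show that $Z(\H)$ is the coordinate ring of the cubic surface with parameters $p^\ell$, in agreement with \cite{Hu}.

\subsection{The Azumaya locus}

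From now on we identify $Z(\H)$ with $Z(\H')$, and $Z(\H_\tau)$ with $Z(\H'_\tau)$.

\begin{prop}\label{prop:azumaya}
Over each smooth point of $\Spec Z(\H')$ there is exactly one irreducible $\H$-module, and its dimension is $|W|\ell^n$. If $\H$ is regular, then all other irreducible $\H$-modules have smaller dimension.
\end{prop}
\begin{proof}
Near a smooth point the maximal Cohen--Macaulay module $\H$ is free over $Z=Z(\H)$. By Lemma~\ref{lem:finite}(i) the determinant of $\H\otimes_Z\H^{\rm op}\to\End_Z(\H)$ has no zero in codimension $1$. So it is a unit, and $\H$ is Azumaya at that point. Conversely, an Azumaya algebra of finite global dimension has a regular center. The irreducible modules outside the Azumaya locus have smaller dimension by \cite[Theorem~III.1.6]{BG}.
\end{proof}

\section{The finite-dimensional $\H$-modules at roots of unity}\label{s:modules}

Fix $\H'=\H(1,p')$. A {\it lift} of $\H'$ is a DAHA $\H(q,p)$ such that $q$ has any order $\ell$ prime to $m$ and $p^\ell=p'$. The algebra $\H'$ is a lift of itself, with position $\kappa$. The previous sections place all lifts in a single category, as follows.

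Let $\chi$ be a maximal ideal of $Z(\H')$, and choose $c\in T$ lying over $\chi\cap A'$. The count leading to (\ref{e:norm}) shows that $F'_{I\setminus[y]I}$ is the same for all cuts $I$ of $\cM'_c$. So $Z(\H'_\tau)$ acts centrally on the whole of $\cC'_c$. Let $\widehat Z$ be the completion of $Z(\H'_\tau)$ at $(\chi,\tau=0)$. Let $\cC$ be obtained from $\cC'_c$ by extending scalars from $Z(\H'_\tau)\otimes_A\widehat A$ to $\widehat Z$, and let $\overline\cC$ be its reduction modulo $\tau$. We write $\cP(\lambda)$ and $I(\lambda,u)$ for the cuts of $\cM'_c$, dropping the primes.

Let $\H$ be a lift with position $\lambda$. By Propositions~\ref{prop:local} and \ref{prop:dilation} there is a sum $P$ of cuts from $\cP(\lambda)$, which contains each of these cuts up to isomorphism, such that
\begin{gather}\label{e:model}
\H_\tau\otimes_{Z(\H_\tau)}\widehat Z\;\cong\;\End_{\cC}(P).
\end{gather}
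Let $\langle P\rangle$ be the category of direct summands of sums of copies of $P$ in $\overline\cC$, with idempotents split formally. The finite-dimensional $\H$-modules supported at $\chi$ are then the linear functors $M$ from $\langle P\rangle$ to finite-dimensional vector spaces. By Proposition~\ref{prop:local}(iii), the module given by $M$ has dimension
\begin{gather}\label{e:dimension}
\ell^n\,|Wc|\int_{E/Y}\dim M\big(I(\lambda,u)\big)\,du,
\end{gather}
where $E/Y$ has volume $1$. The category of all finite-dimensional $\H$-modules is the direct sum of these categories over $\chi$.

\subsection{Nonresonant parameters}

Choose a square root $\eta$ of $q$ with $\eta^\ell=(-1)^{\ell-1}$. Let $G\subset\C^\times$ be the group generated by the numbers $p_i\eta^{-2\kappa_i}$. In the reduced types these numbers are the $t_\alpha$. We call $p$ {\it nonresonant} if $G$ contains no $\ell$th root of unity other than $1$. Positive real $t_\alpha$ are nonresonant. So is an equal parameter $t$ whose order is infinite or prime to $\ell$.

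\begin{thm}\label{thm:equiv}
Suppose that $p$ is nonresonant. Then there is an equivalence from the category of finite-dimensional $\H(1,p^\ell)$-modules to that of finite-dimensional $\H(q,p)$-modules. It is linear over the center and multiplies all dimensions by $\ell^n$.
\end{thm}
\begin{proof}
The order of $\eta$ is $\ell$ if $\ell$ is odd, and $2\ell$ if $\ell$ is even. In both cases $G\cap\langle\eta\rangle=1$. Since $\Pi$ is divisible, there is a homomorphism $\theta:\C^\times\to\Pi$ with
\begin{gather*}
\theta(G)=0,\qquad\quad\theta(\eta)=\frac{1-\ell}{2\ell}.
\end{gather*}
Then $\theta(q)=1/\ell$, and we may take $\theta_i=\kappa_i(1-\ell)/\ell$. The position (\ref{e:position}) is $\lambda=\kappa$. So for every $\chi$ the lifts $\H$ and $\H'$ define the same category $\langle P\rangle$. The assertion on dimensions follows from (\ref{e:dimension}).
\end{proof}

\subsection{The number of irreducible modules}

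We now allow resonance. The aim of this subsection is the following theorem.

\begin{thm}\label{thm:count}
Any two regular lifts of $\H'$ have the same number of irreducible modules at each central character. In particular this holds for $\H(q,p)$ and $\H(1,p^\ell)$ when both are regular.
\end{thm}

Two lemmas are needed. The first says that the position is invisible away from $\tau=0$.

\begin{lem}\label{lem:generic}
Let $\lambda$, $\lambda'$ be real vectors. In $\cC[\tau^{-1}]$ each cut $I\in\cP(\lambda)$ is a direct summand of a finite sum of cuts from $\cP(\lambda')$.
\end{lem}
\begin{proof}
For any cut $J$ we have $F'_{I\setminus J}\in\Hom(J,I)$ and $F'_{J\setminus I}\in\Hom(I,J)$. So it suffices to show that the ideal of $S$ generated by the products
\begin{gather*}
F'_{I\setminus J}\,F'_{J\setminus I}\qquad\quad\hbox{for all $J\in\cP(\lambda')$}
\end{gather*}
contains a power of $\tau$. Let $\mathfrak p$ be a prime ideal of $S$ with $\tau\notin\mathfrak p$, and let $\cM_{\mathfrak p}$ be the set of walls $\mu\in\cM'_c$ with $f'_\mu\in\mathfrak p$. We must find $J\in\cP(\lambda')$ which agrees with $I$ on $\cM_{\mathfrak p}$.

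The formula $L(x)=\log(e^x/c(x))$, with $e^x\in\cO'$, defines an additive map from $X$ to the maximal ideal of $S$. Write a wall $\mu\in\cM'_c$ as $(i_\mu,x_\mu+j)$. Then
\begin{gather*}
f'_\mu=1-\exp\big(\sigma_{i_\mu}\tau+L(x_\mu)\big),
\end{gather*}
which is $\sigma_{i_\mu}\tau+L(x_\mu)$ times a unit.

Suppose that $\sum n_\mu x_\mu=0$, where the sum is over finitely many $\mu\in\cM_{\mathfrak p}$ and the $n_\mu$ are integers. Then $(\sum n_\mu\sigma_{i_\mu})\tau\in\mathfrak p$, so $\sum n_\mu\sigma_{i_\mu}=0$. The $\sigma_i$ are linearly independent over $\Q$. Hence for each $i$ the $n_\mu$ with $i_\mu=i$ add up to zero. In particular $\sum n_\mu(\lambda_{i_\mu}-\lambda'_{i_\mu})=0$.

It follows that there is a point $v\in E$ with
\begin{gather*}
x_\mu(v)=\lambda_{i_\mu}-\lambda'_{i_\mu}\qquad\quad\hbox{for all $\mu\in\cM_{\mathfrak p}$}.
\end{gather*}
Write $I=I(\lambda,u)$ with $u$ in general position. Then $J=I(\lambda',u+v)$ agrees with $I$ on $\cM_{\mathfrak p}$.
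\end{proof}

The second lemma says that inverting $\tau$ does not lose the number we want. Let $G_0$ denote the Grothendieck group of finitely generated modules.

\begin{lem}\label{lem:G0}
Let $\H$ be a regular lift, and let $\Lambda$ be the algebra \textup{(\ref{e:model})}. Then $G_0(\Lambda[\tau^{-1}])$ is free, and its rank is the number of irreducible $\H$-modules with central character $\chi$.
\end{lem}
\begin{proof}
The algebra $\Lambda$ is finite over the complete local ring $\widehat Z$, and $\tau$ is a central nonzero divisor in its radical. The irreducible modules of $\Lambda$ and of $\Lambda/\tau\Lambda$ are the irreducible $\H$-modules with central character $\chi$. They have finite projective dimension over $\H$, hence over $\Lambda/\tau\Lambda$, and hence over $\Lambda$. So both algebras have finite global dimension. For each of them, $G_0$ is therefore free on the classes of the projective covers of the irreducible modules.

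Consider the localization sequence
\begin{gather*}
G_0(\Lambda/\tau\Lambda)\to G_0(\Lambda)\to G_0(\Lambda[\tau^{-1}])\to0.
\end{gather*}
Each projective cover over $\Lambda/\tau\Lambda$ has the form $Q/\tau Q$ with $Q$ projective over $\Lambda$. Its class in $G_0(\Lambda)$ is $[Q]-[Q]=0$. Thus the first map vanishes and the second is an isomorphism.
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:count}.}
Let $P_1$, $P_2$ be the objects attached to the two lifts. By Lemma~\ref{lem:generic}, each of them is a direct summand of a multiple of the other in $\cC[\tau^{-1}]$. So the algebras $\End_\cC(P_1)[\tau^{-1}]$ and $\End_\cC(P_2)[\tau^{-1}]$ are Morita equivalent, and their groups $G_0$ are isomorphic. Now apply Lemma~\ref{lem:G0}.
\hfill$\square$

\medskip

In a reduced type, suppose that all $t_\alpha$ are powers of $q$. Then
\begin{gather}\label{e:skew}
\H'=\C[T\times T^\vee]\rtimes W,\qquad\quad\hbox{where }\;T^\vee=\Hom(Y,\C^\times).
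\end{gather}
This algebra is regular. Its irreducible modules over the orbit of $(b,b^\vee)$ correspond to the irreducible representations of $W_{b,b^\vee}$. So Theorem~\ref{thm:count} counts the irreducible modules of every regular $\H$ of this kind, including the twisted types and unequal parameters.

\subsection{The parameters $t=q^k$}

In this subsection the type is reduced and untwisted, $Y=X^*$ and $m=1$. Let
\begin{gather*}
U=\{\lambda\in\R\mid P_W(\exp(2\pi\sqrt{-1}\,\lambda))\neq0\}.
\end{gather*}
Its complement consists of the nonintegral fractions $j/d$, where $d$ is a degree of $W$. The component of $U$ containing $0$ is the interval $(-1/h,1/h)$.

\begin{thm}\label{thm:integral}
Let $q$ be a root of unity of any order $\ell$, let $k\in\Z$, and let $\H$ be the DAHA with all $t_\alpha=q^k$. Then $Z(\H)\cong\C[T\times T^\vee]^W$ and the following hold:
\begin{enumerate}
\item The number of irreducible $\H$-modules over the orbit of $(b,b^\vee)$ is at most the number of conjugacy classes of $W_{b,b^\vee}$. Equality holds if $k/\ell\in U$.

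\item For $k/\ell\in U$, the category of finite-dimensional $\H$-modules depends only on the component of $U$ containing $k/\ell$, up to equivalences linear over the center. The dimensions of corresponding modules have the form $\ell^nD(k/\ell)$, where $D$ is a piecewise polynomial function on that component.

\item For $|k|<\ell/h$, this category is equivalent to the category of $W$-equivariant sheaves of finite length on $T\times T^\vee$. In particular the irreducible $\H$-modules are parametrized by the $W$-orbits of triples $(b,b^\vee,\pi)$, where $\pi$ is an irreducible representation of $W_{b,b^\vee}$.
\end{enumerate}
\end{thm}

The proof needs one more lemma. It says that new cuts add nothing to a regular lift.

\begin{lem}\label{lem:maximal}
Let $\H_1$, $\H_2$ be lifts with positions $\lambda_1$, $\lambda_2$ and objects $P_1$, $P_2$. If $\cP(\lambda_1)\subseteq\cP(\lambda_2)$ and $\H_1$ is regular, then $\langle P_1\rangle=\langle P_2\rangle$.
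\end{lem}
\begin{proof}
Let $\Lambda=\End_{\overline\cC}(P_1\oplus P_2)$, and let $\epsilon\in\Lambda$ be the projection onto $P_1$. We have to show that $\Lambda\epsilon\Lambda=\Lambda$.

Since $P_1\in\langle P_2\rangle$, the algebra $\Lambda$ is Morita equivalent to the completion of $\H_2$ at $\chi$. By \S\ref{s:finite} it is maximal Cohen--Macaulay over $\overline Z=\widehat Z/\tau\widehat Z$, and it is Azumaya at the primes of height at most $1$.

The algebra $\epsilon\Lambda\epsilon$ is the completion of $\H_1$, so its global dimension is at most $2n=\dim\overline Z$. A system of parameters of $\overline Z$ is a regular sequence on $\epsilon\Lambda$. Dividing by it raises the projective dimension over $\epsilon\Lambda\epsilon$ by $2n$. Hence $\epsilon\Lambda$ is projective over $\epsilon\Lambda\epsilon$. Consequently
\begin{gather*}
\Lambda\epsilon\otimes_{\epsilon\Lambda\epsilon}\epsilon\Lambda\;\longrightarrow\;\Lambda
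\end{gather*}
is a map between maximal Cohen--Macaulay $\overline Z$-modules.

The idempotent $\epsilon$ is nonzero at every prime, because $\epsilon\Lambda\epsilon$ contains $\overline Z$. So the map is bijective wherever $\Lambda$ is Azumaya. A map of maximal Cohen--Macaulay modules which is bijective in codimension at most $1$ is bijective.
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:integral}.}
The algebra $\H$ is a lift of (\ref{e:skew}), so Theorem~\ref{thm:center} gives its center. By (\ref{e:position}) it has the position whose entries all equal $-k/\ell$. We consider only constant vectors $\lambda$ and regard them as real numbers. Every rational number is the position of a lift of this kind. By Lemma~\ref{lem:regular} such a lift is regular when its position lies in $U=-U$. The equality in (i) now follows from Theorem~\ref{thm:count}.

Fix $\chi$ and $c$. For a given cut $I$, the pairs $(\lambda,u)$ with $I(\lambda,u)=I$ form an open convex polyhedron, defined by finitely many rational inequalities. So $\{\lambda\mid I\in\cP(\lambda)\}$ is an open interval with rational or infinite endpoints. As $\lambda$ ranges over a bounded set, only finitely many $Y$-orbits of cuts occur, since $u$ can be translated into a bounded set. Therefore the endpoints form a locally finite set $\Sigma\subset\Q$, and:
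\begin{itemize}
\item $\cP(\lambda)$ is constant on each component of $\R\setminus\Sigma$;
\item for each $\lambda_0\in\R$ we have $\cP(\lambda_0)\subseteq\cP(\lambda)$ for all $\lambda$ near $\lambda_0$.
\end{itemize}

Take $\lambda_0=-k/\ell$ and a nearby rational $\lambda\in U$. Then the completion of $\H$ at $\chi$ is Morita equivalent to a corner algebra of the completion of a regular lift. A corner algebra has no more irreducible modules than the whole algebra. This proves the inequality in (i).

If $\lambda_0\in\Sigma\cap U$, then Lemma~\ref{lem:maximal} shows that $\langle P\rangle$ is the same at $\lambda_0$ and at the nearby rational positions on both sides. Hence $\langle P\rangle$ is the same for all rational positions in a component of $U$. This gives the equivalences in (ii). The integral in (\ref{e:dimension}) is a linear combination of the volumes of the regions of $E/Y$ cut out by the arrangement. These volumes are piecewise polynomial in $\lambda$, which completes (ii).

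For (iii), compare $\H$ with the algebra (\ref{e:skew}), which is the case $\ell=1$, $k=0$.
\hfill$\square$

\end{document}
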